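\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\tC}{\tilde{\mathcal C}}
\newcommand{\tH}{\tilde{\mathcal H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Exp}{\mathrm{exp}}
\newcommand{\tExp}{\widetilde{\mathrm{exp}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\huge Mirror extensions of local nets\\ beyond rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
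We attach a mirror to every irreducible extension of every subnet of a
conformal net. The assumptions of complete rationality, cofiniteness and
normality in Xu's theorem are all removed, and the extension may have
infinite index. The proof shows that the multiplicity space of a finite index
sector is always a finite index representation of the coset. As a consequence
every completely rational subnet is cofinite, and the coset of two completely
rational nets is completely rational. MSC: 81T40, 81R15, 46L37.
\end{abstract}

\section{Introduction}

A coset theory is defined as a commutant, so its properties have to be
inferred from the two theories one starts with. The mirror construction of Xu
\cite{X1} is an inference of this kind. It turns local extensions of a subnet
into local extensions of the coset, and it has produced many rational
theories, among them holomorphic nets of central charge $24$ \cite{X3}. In
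this paper we show that the construction works for arbitrary conformal nets.
We also show that the hypothesis of Xu's theorem which is hardest to verify,
cofiniteness, follows from the others.

To state the results, let $\A\subset\B$ be a subnet with coset
$\tA(I)=\A(I)'\cap\B(I)$. By a \emph{sector} we always mean an irreducible
covariant representation of finite index, up to equivalence. Let $\Exp$ be the
set of sectors $\lambda$ of $\A$ which occur in the vacuum representation of
$\B$, and let $(1,\lambda)$ be the representation of $\tA$ on the multiplicity
space of $\lambda$. Th.~3.8 of \cite{X1} assumes that $\A$ and $\B$ are
completely rational and that $\A\subset\B$ is cofinite and normal. To an
irreducible extension $\A\subset\C$ with spectrum
$\sum_{\lambda\in\Exp}m_\lambda\lambda$ it assigns an irreducible extension
$\tA\subset\tC$ with spectrum $\sum_{\lambda\in \Exp} m_\lambda(1,\lambda)$.

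Our main result (Th.~\ref{main}) applies to any subnet of a conformal net, to
any strongly additive subnet of a M\"obius covariant net, and to any
irreducible extension $\A\subset\C$. If $m_\lambda$ is the multiplicity of
$\lambda$ in $\C$, then
$$\bigoplus_{\lambda\in\Exp}m_\lambda\,(1,\lambda)$$
is the vacuum representation of a canonical local net $\tC\supset\tA$. When
this representation contains the vacuum of $\tA$ a finite number $n$ of times,
$\tC$ is a direct sum of $n$ irreducible extensions. For a normal subnet
$n=1$. In that case $\C\mapsto\tC$ is a bijection between the extensions of
$\A$ and of $\tA$ which are built from sectors occurring in $\B$. It preserves
the index, finite or not, and applying it twice gives back $\C$.

The main step is the inequality $d((1,\lambda))\le d(\lambda)$
(Prop.~\ref{finite}). It leads to our second result (Th.~\ref{cofinite}): if
$\A$ is completely rational, then for every $\B$
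$$[\B(I):\A(I)\vee\tA(I)]\le\mu_\A .$$
Hence \emph{the coset of a completely rational subnet of a completely rational
net is completely rational}. Cofiniteness was introduced in \cite{X2} in order
to attack the conjecture that cosets of loop group nets are rational, and it
was proved there for certain series of inclusions. As far as we know it has
since been obtained only for particular families, or from the prior knowledge
that the coset vertex operator algebra (VOA) is strongly rational (cf.\
\cite{Te}, \cite{Gui}, \cite{OA}, \cite{DJX2}).

Several earlier results are close to ours. For rational nets, the matching of
sectors in a normal inclusion is due to Rehren \cite{Reh}, and the reversal of
the braiding appears in \cite{X1} and \cite{Bi}. For modular and braided
fusion categories, algebras in a product category and their composition are
studied in \cite{FFRS}, \cite{DNO} and \cite{Ka}; our construction is an
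operator algebraic counterpart of such a composition. Mirror extensions of
VOAs were constructed in \cite{DJX}, \cite{Lin} and \cite{CKM}. The most
general result of this type known to us is McRae's theorem \cite{Mc}, which
already contains the idea that rigidity passes from a subalgebra to its coset.
It assumes that the two subalgebras are each other's commutants, that the
whole algebra decomposes over a semisimple ribbon category of modules of the
first, and that the second has a suitable vertex tensor category. None of
these is assumed here. Extensions of infinite index are constructed from
categorical data in \cite{DG} and \cite{XZ}. Like those papers we work with
charged fields, following \cite{DHR} and \cite{ILP}. Instead of transporting a
Q-system, however, we realize $\tC$ directly on a Hilbert space of
intertwiners $X$ from $\C$ to $\B$, by the operators $X\mapsto b^*Xc$, where
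$b$ and $c$ are fields of the same charge.

The simplest example in \cite{X1} is the mirror of
$SU(2)_{10}\subset Spin(5)_1$ inside $SU(20)_1$. Here $SU(20)_1$ can now be
replaced by any net $\B$ containing $SU(2)_{10}$. If the spin $3$ sector
$\lambda$ occurs in $\B$ and $(1,\lambda)$ does not contain the vacuum, then
the coset has an irreducible extension with spectrum $\id+(1,\lambda)$. If
$\B$ is completely rational, so is this extension.

In \S2 we fix notation and prove that there are enough charged fields. \S3
treats the representations $(1,\lambda)$ and proves the main theorem. \S4
contains the cofiniteness theorem, examples, and two questions which we leave
open.

\section{Preliminaries}

\subsection{Preliminaries on sectors}

We recall some facts from \cite{LRo}. An endomorphism $\rho$ of a type III
factor has finite index if and only if there are an endomorphism $\bar\rho$
and intertwiners $r\in\Hom(\id,\bar\rho\rho)$,
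$\bar r\in\Hom(\id,\rho\bar\rho)$ with
\begin{equation}\label{conj}
\bar r^*\rho(r)=1,\qquad r^*\bar\rho(\bar r)=1 .
\end{equation}
The dimension $d(\rho)$, the square root of the minimal index, is the minimum
of $\|r\|\,\|\bar r\|$ over all solutions. It is additive and multiplicative,
and we put $d(\rho)=\infty$ if the index is infinite. From now on
$(r,\bar r)$ is a standard solution, so that
$r^*r=\bar r^*\bar r=d(\rho)$. Then $\tau_\rho(z)=\bar r^*z\bar r$ is the trace
on $\Hom(\rho,\rho)$ which gives the value $d(\lambda)$ to a minimal
projection of type $\lambda$. Products of standard solutions are standard, so
\begin{equation}\label{ptr0}
\tau_{\sigma\rho}(z)=\tau_\sigma\big(\sigma(\bar r)^*z\,\sigma(\bar r)\big),
\qquad z\in\Hom(\sigma\rho,\sigma\rho).
\end{equation}

The next lemma is due to Connes and to Combes and Delaroche (cf.\ \cite{CD}).
We include its short proof, which uses standard modular theory \cite{T}.

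\begin{lemma}\label{expect}
Let $N\subset M$ be factors with separable predual, admitting a faithful
normal conditional expectation $E:M\to N$. If two normal conditional
expectations $E_1,E_2:M\to N$ agree on $N'\cap M$, then $E_1=E_2$.
\end{lemma}

\begin{proof}
Replacing $E_i$ by $(E_i+E)/2$, we may assume that both are faithful. Let
$\varphi$ be a faithful normal state of $N$, and put
$\varphi_i=\varphi\circ E_i$ and $Q=N\vee(N'\cap M)$. The modular groups of
$\varphi_1$ and $\varphi_2$ agree on $N$, so the cocycle
$u_t=[D\varphi_2:D\varphi_1]_t$ lies in $N'\cap M$. Since $Q$ is invariant
under $\sigma^{\varphi_1}$, there is a $\varphi_1$-preserving expectation
$F:M\to Q$. Let $\chi$ be the weight on $Q$ with
$[D\chi:D\varphi_1|_Q]_t=u_t$. Then $[D(\chi\circ F):D\varphi_1]_t=u_t$, so
$\varphi_2=\chi\circ F$, and in particular $\varphi_2=\varphi_2\circ F$. For
$x\in N$ and $p\in N'\cap M$ we have $\varphi_i(xp)=\varphi(x)E_i(p)$. Thus
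$\varphi_1=\varphi_2$ on $Q$, hence on $M$. An expectation preserving a given
faithful state is unique, so $E_1=E_2$.
\end{proof}

\subsection{Local nets}

A \emph{net} $\A$ is a local M\"obius covariant net on $S^1$, on a separable
Hilbert space $\HH_\A$, with positive energy and a unique vacuum vector
$\Omega$ (axioms A--F in \S2.2 of \cite{X1}). If the vacuum is cyclic but not
required to be unique, we speak of a \emph{possibly reducible net}. A net is
\emph{conformal} if it is diffeomorphism covariant. We use freely the
Reeh--Schlieder theorem, additivity, Haag duality and the fact that the
dilations of an interval give its modular group (\cite{GL}, \S1). The local
algebras of a net are type $\mathrm{III}_1$ factors unless the net is trivial.
Throughout, $\A$ is nontrivial, and $I,J$ denote intervals.

Representations act on separable Hilbert spaces, and
$\Hom(\kappa_1,\kappa_2)$ is the space of bounded operators which intertwine
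all local algebras. If $\kappa_1$ is irreducible, this is a Hilbert space with
$\langle S,T\rangle=S^*T$. A representation $\kappa$ is \emph{covariant} if the
M\"obius action is implemented by a positive energy representation $U_\kappa$
of the universal covering group. As in the introduction, \emph{sectors} are
irreducible, covariant and of finite index. A representation is
\emph{discrete} if it is a direct sum of sectors. For any $\kappa$ the map
$T\otimes\zeta\mapsto T\zeta$ identifies
$\bigoplus_\lambda\Hom(\lambda,\kappa)\otimes\HH_\lambda$, summed over the
sectors, with the largest discrete subrepresentation of $\kappa$.

Let $\Delta(I)$ be the category of covariant finite index representations on
$\HH_\A$ which are localized in $I$. We need the following facts from \S2 of
\cite{GL}. Every covariant finite index representation is equivalent to one in
$\Delta(I)$. Each $\rho\in\Delta(I)$ gives endomorphisms $\rho_J$ of $\A(J)$
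for $J\supset I$. The category $\Delta(I)$ is a braided $C^*$-tensor category
with direct sums, subobjects and conjugates. Finally, local intertwiners are
global:
\begin{equation}\label{locglob}
\Hom(\rho,\sigma)=\Hom(\rho_I,\sigma_I)\subset\A(I),\qquad
\rho,\sigma\in\Delta(I).
\end{equation}
The braiding is $\epsilon(\rho,\sigma)=t^*\rho(t)$, where $t$ is a unitary
intertwiner from $\sigma$ to a copy of $\sigma$ localized to a fixed side of
$I$.

For any representation $\kappa$ and $\rho\in\Delta(I)$, the composition
$\kappa\rho$ acts on the space of $\kappa$. It equals $\kappa_J\circ\rho_J$ on
$\A(J)$ for $J\supset I$, and $\kappa_{I'}$ on $\A(I')$. By additivity,
intertwining relations need only be checked on these algebras. In particular
$\Hom(\kappa_1,\kappa_2)\subset\Hom(\kappa_1\rho,\kappa_2\rho)$.

Call an intertwiner \emph{finite} if it is a finite sum of operators $TR^*$,
where $R\in\Hom(\lambda,\kappa_1)$, $T\in\Hom(\lambda,\kappa_2)$ and $\lambda$
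is a sector. Finite intertwiners form a $*$-ideal, and they remain finite as
elements of $\Hom(\kappa_1\rho,\kappa_2\rho)$. For finite
$Z\in\Hom(\kappa,\kappa)$ put
$$\tau_\kappa(Z)=\sum_\lambda d(\lambda)\,
\mathrm{Tr}\big(Z|_{\Hom(\lambda,\kappa)}\big),$$
where $Z$ acts by composition. This is a positive functional, and
$\tau(XY)=\tau(YX)$ whenever $X$ or $Y$ is finite. If
$Z\in\Hom(\kappa\rho,\kappa\rho)$ satisfies $Z=fZf$ for a finite projection
$f\in\Hom(\kappa,\kappa)$, then (\ref{ptr0}), applied to the subrepresentation
defined by $f$, gives
\begin{equation}\label{ptr}
\tau_{\kappa\rho}(Z)=\tau_\kappa\big(\kappa(\bar r)^*Z\,\kappa(\bar r)\big).
\end{equation}

\begin{lemma}\label{cov}
Let $\kappa$ be a covariant representation and $\lambda$ a sector.

(1) The formula $g\cdot T=U_\kappa(g)TU_\lambda(g)^*$ defines a positive
energy unitary representation on $\Hom(\lambda,\kappa)$. It is trivial if this
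space is finite dimensional.

(2) If $\kappa$ has finite index, then $S\mapsto S\Omega$ maps
$\Hom(\id,\kappa)$ isometrically onto the space of $U_\kappa$-invariant
vectors.
\end{lemma}

\begin{proof}
(1) The action is clearly unitary and continuous, and its tensor product with
$U_\lambda$ is contained in $U_\kappa$. Positivity of the energy is equivalent
to positivity of the generator of translations (\cite{GL}, Appendix B). The
spectrum of this generator in $U_\lambda$ is dilation invariant, so it
contains $0$. Hence a negative point in the spectrum on
$\Hom(\lambda,\kappa)$ would be in the spectrum for $U_\kappa$, which is
impossible. The last assertion holds because the covering group has no
nontrivial finite dimensional unitary representations.

(2) By (1), $S\Omega$ is invariant. Conversely, an invariant unit vector $\xi$
defines a normal dilation invariant state of $\A(I)$. The dilations act
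ergodically, so this is the vacuum state, and $a\Omega\mapsto\kappa_I(a)\xi$
extends to an isometry $S_I$. We have $S_I=S_J$ for $I\subset J$. So $S_I$ is
independent of $I$ and is an intertwiner.
\end{proof}

An \emph{extension} of $\A$ is a net $\B$ containing $\A$ as a M\"obius
covariant subnet. We write $\pi_\B$ for the representation of $\A$ on
$\HH_\B$, and usually omit it from formulas. Let $e_\B:\HH_\A\to\HH_\B$ be the
isometry $a\Omega\mapsto a\Omega$. The map $b\mapsto e_\B^*be_\B$ is a faithful
normal conditional expectation of $\B(I)$ onto $\A(I)$. The extension is
\emph{irreducible} if $\A(I)'\cap\B(I)=\mathbb C$. Since $\pi_\B$ is
equivalent to the dual canonical endomorphism (\cite{LR}, \S3), an irreducible
extension has index
\begin{equation}\label{index}
[\B:\A]=d(\pi_\B)\in[1,\infty].
\end{equation}
If $\pi_\B$ is discrete, its decomposition into sectors is the
\emph{spectrum} of the extension. An isomorphism of extensions is a unitary
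which preserves the vacuum, the local algebras and the embedding of $\A$.

\begin{definition}\label{coset}
Put $\tA(I)=\A(I)'\cap\B(I)$. We say that $\A\subset\B$ \emph{has a coset} if
$\tA(I)$ commutes with $\A(J)$ for all $I$ and $J$. In that case the subnet
$\tA$ is the \emph{coset}. The inclusion is \emph{normal} if moreover
$\tA(I)'\cap\B(I)=\A(I)$, and \emph{cofinite} if $\A(I)\vee\tA(I)\subset\B(I)$
has finite index.
\end{definition}

An inclusion clearly has a coset if it is irreducible or if $\A$ is strongly
additive. Every subnet of a conformal net has a coset, by results of K\"oster
\cite{Ko} and Weiner (cf.\ \cite{CKLW}, \S3.4). We regard $\tA$ as a net on
$\HH_{\tA}=\overline{\tA(I)\Omega}$.

\subsection{Charged fields}

From here to the end of \S3, $\A\subset\B$ is an inclusion which has a coset.
We write $\pi=\pi_\B$ and $e=e_\B$. For $\rho\in\Delta(I)$ the space of
\emph{fields of charge $\rho$} is
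\begin{align*}
\B_\rho(I)&=\B(I)\cap\Hom(\pi,\pi\rho)\\
&=\{b\in\B(I): ba=\rho_J(a)b\ \text{ for all } J\supset I,\ a\in\A(J)\}.
\end{align*}
It is a weakly closed bimodule over $\B_\id(I)=\tA(I)$, and we have
$$\B_\rho(I)^*\B_\rho(I)\subset\tA(I),\quad
\B_\rho(I)\B_\sigma(I)\subset\B_{\rho\sigma}(I),\quad
\Hom(\rho,\sigma)\B_\rho(I)\subset\B_\sigma(I).$$
For $b\in\B_\rho(I)$, (\ref{conj}) gives
\begin{equation}\label{hat}
\hat b:=b^*\bar r\in\B_{\bar\rho}(I),\qquad b=\hat b^*r .
\end{equation}

If $p\in\tA(I)$, then $pe\in\Hom(\id,\pi)$ and $\|pe\|=\|p\Omega\|$. By
continuity, every $\xi\in\HH_{\tA}$ determines $V_\xi\in\Hom(\id,\pi)$ with
$V_\xi\Omega=\xi$. These operators satisfy
$V_\xi^*V_\eta=\langle\xi,\eta\rangle$, and $pV_\xi=V_{p\xi}$ for $p$ in any
$\tA(J)$.

For irreducible inclusions the following lemma is essentially contained in
\S3 of \cite{ILP}. We need it when the coset is large.

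\begin{lemma}\label{key}
(1) Let $\rho\in\Delta(I)$. Every $S\in\Hom(\id,\pi\rho)$ is of the form
$bV_\xi$ with $b\in\B_\rho(I)$ and $\xi\in\HH_{\tA}$.

(2) If $\lambda\in\Delta(I)$ is irreducible, then
$\{b^*e:b\in\B_\lambda(I)\}$ is dense in $\Hom(\lambda,\pi)$.
\end{lemma}

\begin{proof}
(1) We may assume that $S$ is an isometry. For $y\in\B(I')$ the operator
$S^*yS$ commutes with $\A(I)$, so it lies in $\A(I')$ by Haag duality. Since
$S$ intertwines the actions of $\A(I')$, the map $E_1(y)=S^*yS$ is a normal
conditional expectation of $\B(I')$ onto $\A(I')$. Its restriction to
$\tA(I')$ is a normal state. As $\tA(I')$ is in standard form on $\HH_{\tA}$,
this state is given by a unit vector $\xi\in\HH_{\tA}$. The map
$E_2(y)=V_\xi^*yV_\xi$ is another normal expectation, with the same
restriction to $\tA(I')=\A(I')'\cap\B(I')$. By Lemma \ref{expect},
$E_1=E_2$.

Thus $S\Omega$ and $\xi$ define the same state of $\B(I')$. The map
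$y\xi\mapsto yS\Omega$, $y\in\B(I')$, extended by zero on the orthogonal
complement, is a partial isometry $v\in\B(I')'=\B(I)$. We have $vV_\xi=S$,
since the two sides agree on $\A(I')\Omega$.

Let $J\supset I$ and $a\in\A(J)$, and put $z=va-\rho_J(a)v\in\B(J)$. Then
$$z\xi=Sa\Omega-\rho_J(a)S\Omega=0 .$$
As $z$ commutes with $\tA(I')$, it vanishes on $\overline{\tA(I')\xi}$. By
Haag duality for $\tA$, this subspace is $q\HH_{\tA}$ for a projection
$q\in\tA(I)$. So $zq\Omega=0$, and $zq=0$ because $\Omega$ is separating for
$\B(J)$. The projection $q$ commutes with $a$ and does not depend on $a$ or
$J$. Hence $b=vq$ belongs to $\B_\rho(I)$, and $bV_\xi=vV_{q\xi}=S$.

(2) Let $(r,\bar r)$ be the standard solution for $\lambda$. By (\ref{conj}),
\begin{equation}\label{frob}
\Hom(\lambda,\pi)\ni T\mapsto T\bar r\in\Hom(\id,\pi\bar\lambda)
\end{equation}
is $d(\lambda)^{1/2}$ times a unitary, with inverse $S\mapsto r^*S$. By (1),
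any $T$ is therefore of the form $r^*bV_\xi$ with $b\in\B_{\bar\lambda}(I)$.
Choose $p_k\in\tA(I)$ with $p_k\Omega\to\xi$. Then
$T=\lim_k(p_k^*b^*r)^*e$, and $p_k^*b^*r\in\B_\lambda(I)$.
\end{proof}

\section{Mirror extensions}

\subsection{Coset construction}

For a sector $\lambda$ of $\A$ put $M_\lambda=\Hom(\lambda,\pi)$, and let
$\Exp$ be the set of $\lambda$ with $M_\lambda\neq0$. Let $(1,\lambda)$ be the
representation of $\tA$ on $M_\lambda$ by left multiplication. It is covariant
by Lemma \ref{cov}(1). By Lemma \ref{key}(2) and (\ref{hat}), for irreducible
$\lambda\in\Delta(I)$,
\begin{equation}\label{nonzero}
\lambda\in\Exp\iff\B_\lambda(I)\ne0\iff\bar\lambda\in\Exp .
\end{equation}
By Lemma \ref{key}(1), $\xi\mapsto V_\xi$ identifies the vacuum representation
of $\tA$ with $(1,\id)$.

\begin{lemma}\label{generator}
Assume that $\tA$ is nontrivial. Let $\rho\in\Delta(I)$ with
$\B_\rho(I)\neq0$.

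(1) There is an isometry $\psi$ with $\B_\rho(I)=\psi\tA(I)$.

(2) For any such $\psi$ there is a covariant representation $\tilde\rho$ of
$\tA$, localized in $I$, such that
\begin{equation}\label{tilde}
p\psi=\psi\tilde\rho_J(p),\qquad p\in\tA(J),\ J\supset I .
\end{equation}
If $\rho$ is irreducible, $\tilde\rho$ is equivalent to $(1,\bar\rho)$.

(3) $d(\tilde\rho)\le d(\rho)$.
\end{lemma}

\begin{proof}
(1) If $0\ne b\in\B_\rho(I)$, then $|b|\in\tA(I)$, and the partial isometry
$\lim_{\varepsilon\to0}b(|b|+\varepsilon)^{-1}$ lies in $\B_\rho(I)$. Since
$\tA(I)$ is a type III factor, we can multiply it on the right by an element
of $\tA(I)$ to get an isometry with the same range. Take a maximal family of
isometries $\psi_i\in\B_\rho(I)$ with orthogonal ranges. It is countable, and
by maximality $b=\sum_i\psi_i\psi_i^*b$ for every $b\in\B_\rho(I)$. Choose
isometries $s_i\in\tA(I)$ with $\sum_is_is_i^*=1$. Then
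$\psi=\sum_i\psi_is_i^*$ is an isometry in $\B_\rho(I)$, and $b=\psi(\psi^*b)$
with $\psi^*b\in\tA(I)$.

(2) The net $\tA$ acts on $\Hom(\id,\pi\rho)$ by left multiplication. If
$\rho=\bigoplus_i\lambda_i$ with $\lambda_i$ irreducible, this representation
is equivalent to $\bigoplus_i(1,\bar\lambda_i)$ by (\ref{frob}), so it is
covariant. By Lemma \ref{key}(1), $\xi\mapsto\psi V_\xi$ is a unitary from
$\HH_{\tA}$ onto $\Hom(\id,\pi\rho)$. Let $\tilde\rho$ be the representation
pulled back to $\HH_{\tA}$, so that
$p\psi V_\xi=\psi V_{\tilde\rho(p)\xi}$. It is localized in $I$ because $\psi$
commutes with $\tA(I')$. By Haag duality $\tilde\rho_J(p)\in\tA(J)$ for
$J\supset I$. Taking $\xi=\Omega$ gives
$p\psi\Omega=\psi\tilde\rho_J(p)\Omega$, and (\ref{tilde}) follows since
$\Omega$ is separating for $\B(J)$.

(3) By (\ref{hat}), $\B_{\bar\rho}(I)\ne0$. Write
$\B_{\bar\rho}(I)=\phi\tA(I)$ with an isometry $\phi$. Let $\sigma$ and
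$\sigma'$ be the representations which (2) attaches to $\psi$ and $\phi$, so
$\sigma=\tilde\rho$. Put
$$s=\phi^*\psi^*\bar r,\qquad\bar s=\psi^*\phi^*r .$$
Both $\psi\phi$ and $\bar r$ are fields of charge $\rho\bar\rho$, so
$s\in\tA(I)$. By (\ref{tilde}), $p\psi\phi=\psi\phi\,\sigma'\sigma(p)$, and
$\bar r$ commutes with $p$. Hence $s\in\Hom(\id,\sigma'\sigma)$. In the same
way $\bar s\in\tA(I)$ and $\bar s\in\Hom(\id,\sigma\sigma')$. Since
$\psi^*\bar r\in\B_{\bar\rho}(I)$, we have
$\phi\phi^*\psi^*\bar r=\psi^*\bar r$. Therefore
\begin{align*}
\bar s^*\sigma(s)&=r^*\phi\psi\sigma(s)=r^*\phi s\psi
=r^*\phi\phi^*\psi^*\bar r\psi\\
&=r^*\psi^*\bar r\psi=\psi^*\rho(r^*)\bar r\psi=1 .
\end{align*}
Exchanging $\rho$ and $\bar\rho$ gives $s^*\sigma'(\bar s)=1$. So $(s,\bar s)$
solves the conjugate equations for $\sigma$, and
$d(\sigma)\le\|s\|\,\|\bar s\|\le\|\bar r\|\,\|r\|=d(\rho)$.
\end{proof}

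\begin{proposition}\label{finite}
For every $\lambda\in\Exp$, the representation $(1,\lambda)$ has finite index
and
$$d((1,\lambda))\le d(\lambda).$$
If $\tA$ is trivial, the left side is to be read as $\dim M_\lambda$.
\end{proposition}

\begin{proof}
If $\tA$ is nontrivial, apply Lemma \ref{generator} to $\rho=\bar\lambda$,
using (\ref{nonzero}). If $\tA$ is trivial, apply the first case to
$\A\otimes1\subset\B\otimes\A$. Its coset is $1\otimes\A$, and the
multiplicity space of $\lambda$ carries $\dim M_\lambda$ copies of the vacuum
representation.
\end{proof}

The case of a trivial coset is the known bound on the multiplicities in an
irreducible local extension (cf.\ \cite{ILP}, \cite{L}).

\subsection{Normal subnets}

In this subsection $\A\subset\B$ is normal and $\tA$ is nontrivial. Then
$\tA\subset\B$ is normal with coset $\A$, so the two subnets play symmetric
roles. Let $\tExp$ be the set of sectors of $\tA$ which occur in $\HH_\B$. Let
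$\Delta_\Exp(I)$ be the full subcategory of $\Delta(I)$ formed by the direct
sums of elements of $\Exp$, and define $\Delta_{\tExp}(I)$ in the same way for
$\tA$. The next proposition extends Th.~3.6 of \cite{Reh} and parts (1)--(4)
of Prop.~3.7 of \cite{X1}. It does not assume that $\pi$ is discrete.

\begin{proposition}\label{mirror}
(1) An object $\rho\in\Delta(I)$ lies in $\Delta_\Exp(I)$ if and only if
$\B_\rho(I)$ contains a unitary. In particular $\Exp$ is closed under fusion.

(2) There is a $*$-equivalence $\rho\mapsto\tilde\rho$ from $\Delta_\Exp(I)$
to $\Delta_{\tExp}(I)$ which reverses the order of tensor products and takes
$\epsilon(\rho,\sigma)$ to $\epsilon(\tilde\rho,\tilde\sigma)^*$.

(3) The map $\lambda\mapsto(1,\lambda)$ is a bijection from $\Exp$ onto
$\tExp$. In particular $(1,\lambda)$ is irreducible. Moreover
$d((1,\lambda))=d(\lambda)$.
\end{proposition}

\begin{proof}
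(1) Let $\lambda\in\Exp$ be localized in $I$, and let $\psi$ be as in Lemma
\ref{generator}. By (\ref{tilde}), $\psi\psi^*$ commutes with $\tA(I)$, so by
normality it lies in $\A(I)$. It also commutes with $\lambda(\A(I))$, so it is
a scalar by (\ref{locglob}). Thus $\psi$ is unitary.

Now let $\rho=\sum_it_i\lambda_i(\cdot)t_i^*$ be a decomposition into
irreducibles. If all $\lambda_i$ are in $\Exp$, choose unitaries
$u_i\in\B_{\lambda_i}(I)$ and isometries $s_i\in\tA(I)$ with
$\sum_i s_is_i^*=1$. Then $\sum_it_iu_is_i^*$ is a unitary in $\B_\rho(I)$.
Conversely, if $u\in\B_\rho(I)$ is unitary, then
$0\neq t_i^*u\in\B_{\lambda_i}(I)$, so $\lambda_i\in\Exp$. The last assertion
follows by multiplying unitaries.

(2) By (1), $\Delta_\Exp(I)$ is equivalent to the tensor category of pairs
$(\rho,u)$ with $u\in\B_\rho(I)$ unitary. It has the same morphisms, and the
product $(\rho,u)(\sigma,v)=(\rho\sigma,uv)$. For such a pair
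$\B_\rho(I)=u\tA(I)$. By Lemma \ref{generator},
$\tilde\rho=\Ad\,u^*|_{\tA}$ is covariant and of finite index, and $u^*$ is a
unitary field of charge $\tilde\rho$ for $\tA\subset\B$. By symmetry,
$(\rho,u)\mapsto(\tilde\rho,u^*)$ is a bijection between the pairs for $\A$
and the pairs for $\tA$. It reverses products.

Given pairs $(\rho,u)$, $(\sigma,v)$ and $t\in\Hom(\rho,\sigma)$, put
$\tilde t=v^*tu\in\tA(I)$. Since $t$ commutes with $\tA$, we have
$\tilde t\in\Hom(\tilde\rho,\tilde\sigma)$. The map $t\mapsto\tilde t$
respects composition and adjoints, and it has the inverse $s\mapsto vsu^*$. If
$t_1$ is a morphism from $(\rho_1,u_1)$ to $(\sigma_1,v_1)$, then the tensor
product $t\rho(t_1)$ is sent to
$$(vv_1)^*t\rho(t_1)uu_1=v_1^*\tilde t\,t_1u_1
=\tilde\sigma_1(\tilde t)\,\tilde t_1 ,$$
which is the tensor product of $\tilde t_1$ and $\tilde t$ in this order.

For the braiding, write $\epsilon(\rho,\sigma)=t^*\rho(t)$, where
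$t\in\Hom(\sigma,\sigma')$ is unitary and $\sigma'$ is localized in an
interval $I_1$ to the chosen side of $I$. By (1) there is a unitary
$v'\in\B_{\sigma'}(I_1)$. Working in an interval containing $I$ and $I_1$, we
see that $s=v'^*tv$ is a unitary intertwiner from $\tilde\sigma$ to a
representation localized in $I_1$. Hence
$\epsilon(\tilde\rho,\tilde\sigma)=s^*\tilde\rho(s)$. By locality $u$ commutes
with $v'$, so
\begin{align*}
(vu)^*\epsilon(\rho,\sigma)\,uv&=u^*(tv)^*u\,(tv)=u^*s^*v'^*uv's\\
&=u^*s^*us=\tilde\rho(s)^*s=\epsilon(\tilde\rho,\tilde\sigma)^* .
\end{align*}

(3) The equivalence induces a bijection of irreducible classes, and
$\tilde\lambda\cong(1,\bar\lambda)$. Together with (\ref{nonzero}) this proves
the first assertion. Lemma \ref{generator}(3), applied to both subnets, gives
the equality of dimensions.
\end{proof}

\subsection{The mirror net}

We drop the assumption of normality. Let $\A\subset\C$ be any irreducible
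extension. Its coset is trivial, so \S2.3 and Prop.~\ref{finite} apply to it.
Put
$$L_\lambda=\Hom(\lambda,\pi_\C),\qquad m_\lambda=\dim L_\lambda\le d(\lambda).$$

Let $\tH$ be the completion of the space of finite intertwiners
$X\in\Hom(\pi_\C,\pi)$ in the inner product
$\langle X,Y\rangle=\tau(X^*Y)$. We write $\|X\|_2$ for its norm. There is a
unitary
\begin{equation}\label{decomp}
\bigoplus_{\lambda\in\Exp}M_\lambda\otimes\overline{L_\lambda}\longrightarrow\tH,
\qquad T\otimes\overline R\mapsto d(\lambda)^{-1/2}\,TR^* .
\end{equation}
We have $\|X\|\le\|X\|_2$ and $\langle TR^*,X\rangle=d(\lambda)T^*XR$. So
$\tH$ can be regarded as a subspace of $\Hom(\pi_\C,\pi)$.

Let $\rho\in\Delta(I)$, $b\in\B_\rho(I)$ and $c\in\C_\rho(I)$. An intertwiner
$X$ from $\pi_\C$ to $\pi$ is also one from $\pi_\C\rho$ to $\pi\rho$. Hence
$$\Phi(b,c)X:=b^*Xc$$
again belongs to $\Hom(\pi_\C,\pi)$, and it is finite if $X$ is.

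\begin{lemma}\label{fields}
$\Phi(b,c)$ is a bounded operator on $\tH$, and
$$\Phi(b_1,c_1)\Phi(b_2,c_2)=\Phi(b_2b_1,c_2c_1),\qquad
\Phi(b,c)^*=\Phi(\hat b,\hat c),$$
where $\hat b=b^*\bar r$ and $\hat c=c^*\bar r$ are formed with the same
$\bar r$.
\end{lemma}

\begin{proof}
Let $X,Y$ be finite. By the trace property and (\ref{ptr}),
\begin{align*}
\|b^*Xc\|_2^2&\le\|b\|^2\,\tau_{\pi_\C}(c^*X^*Xc)
=\|b\|^2\,\tau_{\pi\rho}(Xcc^*X^*)\\
&\le\|b\|^2\|c\|^2\,\tau_{\pi\rho}(XX^*)=d(\rho)\|b\|^2\|c\|^2\|X\|_2^2 .
\end{align*}
So $\Phi(b,c)$ is bounded, and by continuity it is given by the same formula
on all of $\tH$. The product formula is immediate. For the adjoint, let
$f\in\Hom(\pi_\C,\pi_\C)$ be the initial projection of $X$, which is finite.
Both $f$ and $X$ commute with $\bar r\in\A(I)$, and $Xf=X$. Using (\ref{ptr}),
\begin{align*}
\langle Y,\Phi(b,c)X\rangle&=\tau_{\pi_\C}(Y^*b^*Xc)
=\tau_{\pi_\C\rho}(fcY^*b^*X)\\
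&=\tau_{\pi_\C}(f\,\bar r^*cY^*b^*\bar r\,X)
=\tau_{\pi_\C}\big((\hat b^*Y\hat c)^*X\big)
=\langle\Phi(\hat b,\hat c)Y,X\rangle . \qedhere
\end{align*}
\end{proof}

\begin{definition}
The \emph{mirror} of $\C$ is the family of von Neumann algebras
$$\tC(I)=\{\Phi(b,c):\rho\in\Delta(I),\ b\in\B_\rho(I),\ c\in\C_\rho(I)\}''$$
on $\tH$, with the vector $X_0=e\,e_\C^*$ and the action
$\tilde U(g)X=U_\B(g)XU_\C(g)^*$ of the M\"obius group.
\end{definition}

\begin{theorem}\label{main}
Let $\A\subset\B$ be an inclusion of nets which has a nontrivial coset $\tA$.
Let $\A\subset\C$ be any irreducible extension, let $m_\lambda$ be the
multiplicity of $\lambda$ in $\pi_\C$, and put
$n=\sum_{\lambda\in\Exp}m_\lambda\dim\Hom(\id,(1,\lambda))$.

(1) The mirror $\tC$ is a possibly reducible net containing $\tA$ as a subnet.
The representation of $\tA$ on its vacuum Hilbert space is
$$\tilde\pi\cong\bigoplus_{\lambda\in\Exp}m_\lambda(1,\lambda).$$

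(2) If $n<\infty$, then $\tC$ is a direct sum of $n$ irreducible extensions of
$\tA$. The sum of their indices is
$\sum_{\lambda\in\Exp}m_\lambda d((1,\lambda))\le[\C:\A]$.

(3) If $\A\subset\B$ is normal, then $n=1$. In this case $\C\mapsto\tC$ is an
index preserving bijection between the isomorphism classes of
\begin{itemize}
\item irreducible extensions of $\A$ whose vacuum representation is a finite
or infinite direct sum of sectors in $\Exp$, and
\item irreducible extensions of $\tA$ whose vacuum representation is a finite
or infinite direct sum of sectors in $\tExp$.
\end{itemize}
Its inverse is the mirror construction for $\tA\subset\B$.
\end{theorem}

\begin{proof}
(1) Isotony is clear. Fields localized in disjoint intervals commute, both in
$\B$ and in $\C$, so Lemma \ref{fields} gives locality.

For $T\in M_\lambda$ and $R\in L_\lambda$ we have
$\tilde U(g)(TR^*)=(g\cdot T)(g\cdot R)^*$ in the notation of Lemma \ref{cov}.
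Since $L_\lambda$ is finite dimensional, $g\cdot R=R$. Thus, under
(\ref{decomp}), $\tilde U$ is the direct sum of the representations on the
spaces $M_\lambda$, each repeated $m_\lambda$ times. It is therefore unitary,
continuous and of positive energy. Let $\alpha_g$ denote the M\"obius action
on each of the nets. If $b$ and $c$ have charge $\rho\in\Delta(I)$, then
$\alpha_g(b)$ and $\alpha_g(c)$ both have charge
$\alpha_g\rho\alpha_g^{-1}\in\Delta(gI)$, and
$$\tilde U(g)\Phi(b,c)\tilde U(g)^*=\Phi(\alpha_g(b),\alpha_g(c)).$$
This proves covariance.

The vector $X_0$ is an invariant unit vector. If $b$ and $c$ have the same
irreducible charge $\lambda$, then
$$\Phi(b,c)X_0=(b^*e)(c^*e_\C)^* .$$
By Lemma \ref{key}(2), applied to $\B$ and to $\C$, and by (\ref{decomp}),
these vectors span a dense subspace. So $X_0$ is cyclic.

Finally, for $p\in\tA(I)$ the operator $\tilde\pi(p)=\Phi(p^*,1)\in\tC(I)$ is
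left multiplication by $p$. This embedding is covariant, and
$\langle X_0,\tilde\pi(p)X_0\rangle=\langle\Omega,p\Omega\rangle$. The
decomposition of $\tilde\pi$ is (\ref{decomp}).

(2) By Prop.~\ref{finite}, each $(1,\lambda)$ is a finite direct sum of
sectors of $\tA$, so $\tilde\pi$ is discrete. By Lemma \ref{cov}(2), the space
$\tH^0$ of invariant vectors has dimension $n$ and consists of the vectors
$S\Omega$ with $S\in\Hom(\id,\tilde\pi)$.

We decompose $\tC$ in the usual way (cf.\ \cite{GL}, \S1). Let $Z$ be the
algebra of elements of $\tC(I)$ fixed by the dilations of $I$. Dilation
invariant vectors are M\"obius invariant (\cite{GL}, Cor.~B.2), so
$ZX_0=\tH^0$ by the mean ergodic theorem. Let $z\in Z$ and let $g$ be close to
the identity. Then $z$ and $\tilde U(g)z\tilde U(g)^*$ lie in a common local
algebra and agree on $X_0$, so they are equal. Hence $z$ is M\"obius
invariant. It therefore lies in every $\tC(J)$, and by locality it commutes
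with all of them. Thus $Z\cong\mathbb C^n$, and its minimal projections $z_k$
split $\tC$ into $n$ nets $z_k\tC$, each with a unique vacuum $\Omega_k$. Each
is an extension of $\tA$, and its vacuum Hilbert space contains exactly one
copy of the vacuum representation of $\tA$. Let $S_k$ be the isometry onto
this copy with $S_k\Omega=\Omega_k$.

To prove irreducibility, let $x\in z_k\tC(I)$ commute with
$\tilde\pi(\tA(I))$. By locality it also commutes with $\tilde\pi(\tA(I'))$.
Let $\sigma$ be a sector of $\tA$ localized in $I$, and let
$R\in\Hom(\sigma,\tilde\pi)$. Then $R^*xS_k$ lies in $\tA(I)$ and intertwines
$\id_I$ with $\sigma_I$. By (\ref{locglob}) it vanishes unless
$\sigma\cong\id$, and it is a scalar if $\sigma=\id$. Since $\tilde\pi$ is
discrete, it follows that $x\Omega_k\in\mathbb C\Omega_k$. So $x$ is a scalar.
The statement on indices follows from (\ref{index}) and Prop.~\ref{finite}.

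(3) By Prop.~\ref{mirror}(3), $(1,\lambda)$ contains the vacuum only for
$\lambda=\id$, so $n=m_\id=1$. Now suppose that
$\pi_\C=\bigoplus_{\lambda\in\Exp}m_\lambda\lambda$. By (1), (2) and
Prop.~\ref{mirror}(3), $\tC$ is an extension of the second kind, and
$$[\tC:\tA]=\sum_\lambda m_\lambda d(\lambda)=[\C:\A].$$
Isomorphic extensions clearly have isomorphic mirrors. Let $\hat\C$ be the
mirror of $\tC$ with respect to $\tA\subset\B$. It acts on a Hilbert space
$\hat\HH$ of $\tA$-intertwiners from $\tH$ to $\HH_\B$. By symmetry, it is
enough to prove that $\hat\C\cong\C$.

For $\eta\in\HH_\C$ define an $\tA$-intertwiner $W\eta:\tH\to\HH_\B$ by
$(W\eta)(X)=X\eta$. Its operator norm is at most $\|\eta\|$. For
$\lambda\in\Exp$, $R\in L_\lambda$ and $\zeta\in\HH_\lambda$, define
$\tA$-intertwiners
$$j_R:M_\lambda\to\tH,\quad T\mapsto d(\lambda)^{-1/2}TR^*,\qquad
k_\zeta:M_\lambda\to\HH_\B,\quad T\mapsto T\zeta .$$
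The representations $(1,\lambda)$ are irreducible and pairwise inequivalent,
so $R\mapsto j_R$ is an antiunitary from $L_\lambda$ onto the multiplicity
space of $(1,\lambda)$ in $\tH$. The map $\zeta\mapsto k_\zeta$ is an isometric
$\A$-intertwiner from $\HH_\lambda$ into the multiplicity space of
$(1,\lambda)$ in $\HH_\B$. It is onto, because that space is irreducible by
Prop.~\ref{mirror}(3) applied to $\tA$. Evaluating on the vectors in
(\ref{decomp}) gives
$$W(R\zeta)=d(\lambda)^{-1/2}k_\zeta j_R^* .$$
We have $d((1,\lambda))=d(\lambda)$ and
$\HH_\C=\bigoplus_{\lambda\in\Exp}L_\lambda\otimes\HH_\lambda$. Comparison
with (\ref{decomp}) for $\hat\HH$ now shows that $W$ is a unitary from
$\HH_\C$ onto $\hat\HH$. The case $R=e_\C$, $\zeta=\Omega$ shows that $W$
preserves the vacuum. Also $W(a\eta)=a\,W\eta$ for $a\in\A(I)$, so $W$
respects the embeddings of $\A$.

Let $\lambda\in\Delta_\Exp(I)$ be irreducible and $c\in\C_\lambda(I)$. Choose
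a unitary $u\in\B_\lambda(I)$, and put $\tilde\lambda=\Ad\,u^*|_{\tA}$ and
$x=\Phi(u,c)\in\tC(I)$. For $p\in\tA(J)$ with $J\supset I$ we have
$x\tilde\pi(p)=\tilde\pi(\tilde\lambda(p))x$. So $u^*\in\B(I)$ and
$x\in\tC(I)$ are fields of the same charge $\tilde\lambda$ over $\tA$. They
define the element $Y\mapsto uYx$ of $\hat\C(I)$, and
$$\big(u\,(W\eta)\,x\big)(X)=uu^*Xc\eta=(Wc\eta)(X).$$
Hence $WcW^*\in\hat\C(I)$.

The algebras generated by $\A(I)$ and all such $c$ form a subnet of $\C$. By
Lemma \ref{key}(2) the vacuum is cyclic for this subnet, so it equals $\C$.
Thus $W\C(I)W^*\subset\hat\C(I)$ for all $I$, and Haag duality gives equality.
\end{proof}

\begin{remark}\rm
The direct sum in (2) cannot be avoided without normality. Let $\A\subset\C$
be irreducible of finite index, let $\D$ be a nontrivial net, and put
$\B=\C\otimes\D$. Then $\tA=\D$, and $(1,\lambda)$ consists of $m_\lambda$
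copies of the vacuum. So $\tC$ is the direct sum of $\sum_\lambda m_\lambda^2$
copies of $\D$.
\end{remark}

\section{Applications}

\subsection{Cosets of completely rational nets}

A net is \emph{completely rational} if it is split, strongly additive and has
finite $\mu$-index \cite{KLM}. We count the trivial net as completely
rational, with $\mu=1$. We use the following known results.

\begin{itemize}
\item[(a)] A completely rational net $\A$ has finitely many irreducible
representations. They have finite index, $\sum_\lambda d(\lambda)^2=\mu_\A$,
and every representation is a direct sum of them (\cite{KLM}, Th.~33 and
Cor.~39). They are covariant \cite{GL1}.
\item[(b)] If $\A_0\subset\B$ has finite index, then $\A_0$ is completely
rational if and only if $\B$ is (\cite{L}, Th.~24). In that case
$\mu_{\A_0}=[\B:\A_0]^2\mu_\B$ (\cite{KLM}, Prop.~24).
\item[(c)] A tensor product of two nets is completely rational if and only if
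both factors are, and $\mu$ is multiplicative (cf.\ \cite{L}).
\end{itemize}

\begin{theorem}\label{cofinite}
Let $\A$ be a completely rational subnet of an arbitrary net $\B$. Then
$\A\subset\B$ is cofinite, and
$$[\B:\A\vee\tA]=\sum_{\lambda\in\Exp}d(\lambda)\,d((1,\lambda))
\le\sum_{\lambda\in\Exp}d(\lambda)^2\le\mu_\A .$$
The coset $\tA$ is completely rational if and only if $\B$ is, and then
$$\mu_\A\,\mu_{\tA}=[\B:\A\vee\tA]^2\mu_\B .$$
\end{theorem}

\begin{proof}
The inclusion has a coset because $\A$ is strongly additive. By (a), $\Exp$ is
finite and $\HH_\B=\bigoplus_{\lambda\in\Exp}M_\lambda\otimes\HH_\lambda$. The
nets $\tA$ and $\A$ act on this space through the representation
$\bigoplus_\lambda(1,\lambda)\otimes\lambda$ of $\tA\otimes\A$. The summand
with $\lambda=\id$ is the vacuum representation, generated by $\Omega$. So
$\B$ is an extension of $\tA\otimes\A\cong\tA\vee\A$. It is irreducible,
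because the relative commutant is the center of the factor $\tA(I)$. The index
formula is (\ref{index}), and the inequalities follow from Prop.~\ref{finite}
and (a). The remaining assertions follow from (b) and (c).
\end{proof}

\begin{corollary}\label{rat}
Let $\A\subset\B$ be completely rational nets with nontrivial coset.

(1) The mirror of any irreducible extension $\C$ of $\A$ is a finite direct
sum of completely rational irreducible extensions of $\tA$.

(2) If $\A\subset\B$ is normal and $\C$ has spectrum
$\sum_{\lambda\in\Exp}m_\lambda\lambda$, then $\tC$ is a completely rational
irreducible extension with spectrum
$\sum_{\lambda\in\Exp}m_\lambda(1,\lambda)$, and
$\mu_{\tC}=\mu_{\tA}/[\C:\A]^2$.

(3) If $\A\subset\B$ is normal and $\mu_\B=1$, then the representation
category of $\tA$ is equivalent to that of $\A$ with the reversed braiding.
\end{corollary}

\begin{proof}
Since $\Exp$ is finite, the number $n$ and the indices in Th.~\ref{main}(2)
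are finite. So (1) and (2) follow from Th.~\ref{main}, Th.~\ref{cofinite} and
(b). In (3), put $i=[\B:\A\vee\tA]$. By Prop.~\ref{mirror}(3),
$$i=\sum_{\lambda\in\Exp}d(\lambda)^2=\sum_{\sigma\in\tExp}d(\sigma)^2
\le\min(\mu_\A,\mu_{\tA}).$$
On the other hand $i^2=\mu_\A\mu_{\tA}$. Hence $\Exp$ and $\tExp$ contain all
sectors, and Prop.~\ref{mirror}(2) applies.
\end{proof}

Part (2) contains Th.~3.8 of \cite{X1}, now without the hypothesis of
cofiniteness. Part (3) was proved in \cite{Bi} under that hypothesis.

\subsection{Cosets from loop groups}

Let $G$ be a compact simply connected Lie group, and let $\A_{G_k}$ be the net
of its loop group at level $k$. It is completely rational. For $SU(N)$ this
was proved in \cite{X4} using \cite{W}, and the general case is in \cite{Gui}
(see also \cite{Te}, \cite{OA}). Let $H$ be another such group, and let
$H\to G$ be a homomorphism with finite kernel. The loops in $H$ generate a
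subnet $\A_{H_l}\subset\A_{G_k}$, where $l$ is determined by $k$ and the Dynkin
indices of the embedding. Th.~\ref{cofinite} gives the following.

\begin{corollary}
For every such $H\to G$ and every level $k$, the inclusion
$\A_{H_l}\subset\A_{G_k}$ is cofinite and its coset is completely rational.
\end{corollary}

A finite index representation of $\A_{G_k}$ restricts to a finite index
representation of $\A_{H_l}\vee\tA_{H_l}$. So the representations of the coset
given by the branching rules are finite sums of sectors, and they generate a
finite dimensional fusion ring. This proves, for all semisimple subgroups, the
first of the two conjectures in \S2.3 of \cite{X2}.

No knowledge of the branching rules is needed. For example, the principal
$SU(2)$ in $E_8$ has Dynkin index $1240$. Its coset in $(E_8)_1$ is a
completely rational net of central charge $8-\frac{620}{207}=\frac{1036}{207}$.
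In the same way, every embedding of $SU(2)_{10}$ or $SU(2)_{28}$ in a loop
group net can be used in Cor.~\ref{rat}, with $\C$ given by the conformal
inclusion in $Spin(5)_1$ or $(G_2)_1$.

\subsection{Mirror extensions of infinite index}

The following example illustrates Th.~\ref{main}(3) when the index is
infinite. Let an infinite compact group $G$ act faithfully on nets $\C$ and
$\D$ by vacuum preserving automorphisms. The inclusion $\C^G\subset\C$ is
irreducible with spectrum $\sum_\chi(\dim\chi)\lambda_\chi$. Here $\chi$ runs
over the irreducible representations of $G$, and the $\lambda_\chi$ are
distinct sectors (cf.\ \cite{DHR}, \cite{Ca}). Likewise $\D^G\subset\D$ has
spectrum $\sum_\chi(\dim\chi)\nu_\chi$.

Put $\B=(\C\otimes\D)^G$ and $\A=\C^G\otimes1$. By irreducibility
$\tA=1\otimes\D^G$ and $\A\subset\B$ is normal. We have
$(1,\lambda_\chi)=\nu_{\bar\chi}$, so $\Exp$ is infinite and the inclusion is
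not cofinite. The mirror of $\C$ has infinite index, and it has the same
spectrum as $\D$. For $G=SO(3)$ and $\C=\A_{SU(2)_1}$, the subnet $\A$ is the
Virasoro net with $c=1$.

We close with two questions that our method does not answer. First, the mirror
only sees the finite index sectors in $\pi_\C$. If $\pi$ and $\pi_\C$ share
irreducible representations of infinite index, we do not know whether the
corresponding multiplicity spaces belong to an extension of $\tA$. Second,
Th.~\ref{cofinite} is a statement about nets. We do not prove that the
corresponding coset VOAs are $C_2$-cofinite, nor the conjecture on rational
VOAs at the end of \cite{X1} beyond its known cases.

\end{document}
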